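\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{conj}[equation]{Conjecture}
\newtheorem{hyp}[equation]{Hypothesis}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmks}[equation]{Remarks}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{cyr}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{cyr}{"58}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\Qlb}{\bar{\mathbb{Q}}_\ell}
\newcommand{\Zl}{\mathbb{Z}_\ell}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\bX}{\bar{X}}
\newcommand{\cl}{\mathrm{cl}}
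\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\tp}{{}^{t}\!}

\title{Cycle classes in continuous $\ell$-adic cohomology\\ over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Beilinson's conjectures predict that, over a number field, a homologically trivial cycle with trivial Abel--Jacobi class vanishes in continuous $\ell$-adic cohomology. We prove this for all cycles on CM abelian varieties, on K3 surfaces of odd Picard number, on the Shimura surfaces attached to cubic division algebras, on surfaces in $\mathbb{P}^3$ outside a thin set, and, for almost all $\ell$, on abelian varieties whose endomorphism algebra has center $\QQ$. For zero-cycles on arbitrary abelian varieties and K3 surfaces we prove it up to infinitely divisible classes.
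\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let $k$ be a number field and let $X$ be a smooth, projective, geometrically connected variety of dimension $d$ over $k$. A cycle of codimension $n$ on $X$ has a class in Jannsen's continuous cohomology group $H^{2n}(X,\Ql(n))$ \cite{Jan88}. This group is filtered, with graded pieces
$$H^i\big(k,H^{2n-i}(\bX,\Ql(n))\big),\qquad i=0,1,2.$$
The cycle therefore has three successive invariants: its geometric class $d_0$, its Abel--Jacobi class $d_1$, and a higher Abel--Jacobi class $d_2$. We write $F^2CH^n(X)$ for the group of cycle classes on which $d_0$ and $d_1$ vanish. For zero-cycles it agrees with the Albanese kernel up to torsion. Beilinson's conjectures \cite{Bei85} predict that $F^2CH^n(X)$ is a torsion group. Esnault and Harris single out the following consequence, which guides their work on automorphic vector bundles.

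\begin{conj}[{\cite[Conjecture~0.1]{EH17}}]\label{conj}
The map $d_2$ is zero. In other words, every $z\in F^2CH^n(X)$ has class $0$ in $H^{2n}(X,\Ql(n))$.
\end{conj}

In \cite{EH17} this is verified for the Chern classes of flat automorphic bundles on projective Shimura varieties, and the construction of Chern classes on minimal compactifications in \cite{EH19} is motivated by the non-proper case. The method is to place these particular classes in a Hecke eigenspace which is understood completely, so it does not apply to other cycles. The analogue of the conjecture for zero-cycles over global function fields is a theorem of Raskind \cite[Theorem~0.1]{Ras95}. Over number fields the conjecture is tied to the vanishing of a Bloch--Kato Selmer group in weight $0$. Such vanishing theorems are available for certain automorphic Galois representations \cite{Fla92,NT23}, and not for general $X$ or general $k$. For rational equivalence itself on varieties with holomorphic $2$-forms, relations are known among special zero-cycles, see for instance \cite{GL23}.

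Our main theorem proves the conjecture for \emph{all} cycles on several large classes of varieties.

\begin{thm}[Theorem~\ref{thm:bound}, Theorem~\ref{thm:cases}]\label{thm:main}
Conjecture~\ref{conj} holds in the following cases.
\begin{itemize}
\item[\rm (i)] $X$ is an abelian variety with complex multiplication over $\bar k$. Here $n$ and $\ell$ are arbitrary.
\item[\rm (ii)] $X$ is an abelian variety and the center of $\End(\bX)\otimes\QQ$ is $\QQ$. Here $\ell$ is arbitrary if $n=2$ or $n=d$. For the other values of $n$ we assume that $X$ has potentially good reduction at the places above $\ell$.
\item[\rm (iii)] $X$ is a K3 surface whose geometric Picard number is odd or equal to $20$.
\item[\rm (iv)] $X$ is a component of a Shimura surface, at neat level, attached to a division algebra of degree $3$ with an involution of the second kind.
\item[\rm (v)] $X$ is a smooth surface of degree $e\ge4$ in $\mathbb{P}^3_k$ whose equation lies outside a thin set, which depends on $e$, $k$ and $\ell$.
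\end{itemize}
In each case the image of $F^2CH^n(X)$ in $H^{2n}(X,\Zl(n))$ is finite.
\end{thm}

Conditions (i)--(iv) are geometric, so the conclusion holds over every number field of definition. Cases (i) and (ii) together include all powers of all elliptic curves, and (ii) includes all powers of an abelian variety with geometric endomorphism ring $\ZZ$. Apart from elliptic curves and the surfaces in (iv) with $p_g=0$, all these varieties carry holomorphic $2$-forms. Their Chow groups over $\mathbb{C}$ are thus very large \cite{Mum68}.

For the remaining abelian varieties and K3 surfaces we obtain a weaker statement.

\begin{thm}[Theorem~\ref{thm:finite}]\label{thm:weak}
Suppose that $n=2$ or $n=d$, and that $H^2(\bX,\Ql)$ is a semisimple Galois module, as is the case for abelian varieties, products of curves and K3 surfaces. Then the image of $F^2CH^n(X)$ in $\varprojlim_s H^{2n}(X,\ZZ/\ell^s(n))$ is finite. On an abelian variety with potentially good reduction above $\ell$, the same holds for every $n$.
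\end{thm}

We do not prove Conjecture~\ref{conj} in general. It remains open, for instance, for the product of two geometrically non-isogenous elliptic curves without complex multiplication (see Remarks~\ref{rmks}). Our results concern cohomology classes, and they do not settle the vanishing of Chern classes in Chow groups conjectured in \cite[\S1.1]{EH17}.

\medskip

The proof has a local and a global part. The class $d_2(z)$ lies in $H^2(k,V)$, where $V=H^{2n-2}(\bX,\Ql(n))$. In \S\ref{sec:local} we show that it vanishes over every completion of $k$. For zero-cycles and for codimension $2$ this requires no hypothesis on $X$ or $\ell$. By Poitou--Tate duality, what remains is controlled by the classes in $H^1(k,W)$, $W=V^\vee(1)$, which are trivial at \emph{every} place of $k$. This is a much stronger condition than lying in the Selmer group, provided that there are enough places at which Frobenius has the eigenvalue $1$ on $W$, that is, at which the reduction of $X$ carries Tate classes. We find such places in two ways in \S\ref{sec:tate}. The first uses a zero weight of the monodromy group. The second uses the places of a real subfield whose Frobenius is close to complex conjugation; for CM abelian varieties these are places of supersingular reduction. Neither argument requires the Selmer group to vanish.

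\medskip

Several ingredients come from earlier work. The local argument for zero-cycles at places prime to $\ell$ is that of Raskind \cite[\S3]{Ras95}. Local-global principles for $H^2$ of $\ell$-adic cohomology were studied by Jannsen \cite{Jan89}. Proposition~\ref{prop:cheb} is a characteristic $0$ form of the choice of auxiliary primes in the Taylor--Wiles method \cite{TW95}, and it rests on Serre's use of Lie algebra cohomology \cite{Ser71}. The Tate classes in Theorem~\ref{thm:criterion}\,(C) are of the kind that appear at inert primes for unitary groups in an odd number of variables in the work of Xiao and Zhu \cite{XZ17}.

\section{Generalities on higher Abel--Jacobi maps}\label{sec:gen}

Let $K$ be a number field or a finite extension of $\Qp$, with absolute Galois group $G_K$. Let $X$ be smooth, projective and geometrically connected of dimension $d$ over $K$, and put $\bX=X_{\bar K}$. Cohomology with coefficients in $\Zl$ or $\Ql$ is continuous cohomology \cite{Jan88}. We fix $n$ with $2\le n\le d$. (Over a number field, Conjecture~\ref{conj} for divisors follows from the Mordell--Weil theorem.) Set
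\begin{equation}\label{VW}
m=d-n+1,\qquad V=H^{2n-2}(\bX,\Ql(n)),\qquad W=H^{2m}(\bX,\Ql(m)).
\end{equation}
Poincar\'e duality gives $W=V^\vee(1)$, and the hard Lefschetz theorem gives $W\simeq V(-1)$. In particular $W\simeq H^2(\bX,\Ql(1))$ if $n=2$ or $n=d$.

The Hochschild--Serre spectral sequence
$$E_2^{a,b}=H^a\big(K,H^b(\bX,\Ql(r))\big)\Longrightarrow H^{a+b}(X,\Ql(r))$$
is compatible with products and vanishes for $a\ge3$. It degenerates at $E_2$ by the hard Lefschetz theorem \cite{Del68}. If $F^\bullet$ is the resulting filtration, we thus have $F^2H^{2n}(X,\Ql(n))=H^2(K,V)$. By definition $F^2CH^n(X)$ is the inverse image of this subspace under the cycle map $\cl$, and
$$d_2\colon F^2CH^n(X)\longrightarrow H^2(K,V)$$
is the restriction of $\cl$. Restriction to a finite extension of $K$ is injective on cohomology with $\Ql$-coefficients. In order to show that $d_2(z)=0$ we may therefore enlarge $K$.

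\begin{lem}\label{lem:dual}
Let $K$ be a finite extension of $\Qp$ and let $z\in F^2CH^n(X)$. Suppose that $W^{G_K}$ is spanned by elements $t$ admitting a lift $\tilde t\in H^{2m}(X,\Ql(m))$ such that
$$\cl(z)\cup\tilde t=0\in H^{2d+2}(X,\Ql(d+1)).$$
Then $d_2(z)=0$.
\end{lem}

\begin{proof}
We have $H^{2d+2}(X,\Ql(d+1))=H^2(K,\Ql(1))=\Ql$. Since $\cl(z)$ lies in $F^2$, the product $\cl(z)\cup\tilde t$ is the value on $(d_2(z),t)$ of the pairing $H^2(K,V)\times H^0(K,W)\to\Ql$. This pairing is perfect by Tate's local duality.
\end{proof}

On a regular scheme where $\ell$ is invertible, cycles have $\ell$-adic classes by absolute purity \cite{Fuj02}. Taking closures, we see that $\cl(z)$ extends to any regular model of $X$ on which $\ell$ is invertible.

Now let $K=k$ be a number field. We call a finite set $S$ of places \emph{admissible} if it contains the places above $\ell$ and $\infty$, and if $X$ has a smooth projective model $\CX$ over the ring $\CO_{k,S}$ of $S$-integers. Let $G_S$ be the Galois group of the maximal extension of $k$ unramified outside $S$. The Leray spectral sequence of $\CX\to\mathrm{Spec}\,\CO_{k,S}$ reads
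\begin{equation}\label{leray}
E_2^{a,b}=H^a\big(G_S,H^b(\bX,\Zl(n))\big)\Longrightarrow H^{a+b}(\CX,\Zl(n)),
\end{equation}
see \cite[II, Proposition~2.9]{Mil06}. All its terms are finitely generated $\Zl$-modules, and those with $a\ge3$ are finite.

\begin{lem}\label{lem:model}
After tensoring with $\Ql$, the second step of the filtration on $H^{2n}(\CX,\Ql(n))$ is $H^2(G_S,V)$. If $z\in F^2CH^n(X)$, the class $y(z)$ of the closure of a representative of $z$ lies in $H^2(G_S,V)$. Its image in $H^2(k,V)$ is $d_2(z)$, and its image in $H^2(k_v,V)$ is $d_2(z_{k_v})$ for each finite place $v$.
\end{lem}

\begin{proof}
The only differential arriving at $E_2^{2,2n-2}\otimes\Ql$ starts from $H^{2n-1}(\bX,\Ql(n))^{G_S}$, which is $0$ by weights \cite{Del80}. This proves the first assertion. The second holds because inflation from $G_S$ to $G_k$ is injective on $H^0$ and on $H^1$. The last follows from the functoriality of the spectral sequences.
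\end{proof}

\section{Cycle classes over local fields}\label{sec:local}

In this section $K$ is a finite extension of $\Qp$, with ring of integers $\CO_K$ and residue field $\kappa$. We allow $\ell=p$.

\begin{prop}\label{prop:local}
The map $d_2\colon F^2CH^n(X)\to H^2(K,V)$ is zero in each of the following cases.
\begin{itemize}
\item[\rm (a)] $n=d$ or $n=2$.
\item[\rm (b)] $X$ has a smooth projective model over the integers of a finite extension of $K$.
\item[\rm (c)] $X$ is an abelian variety and $\ell\neq p$.
\end{itemize}
\end{prop}

Throughout the proof we fix $z\in F^2CH^n(X)$ and enlarge $K$ whenever it is convenient.

\subsection{Zero-cycles and cycles of codimension two}

\begin{proof}[Proof of Proposition~\ref{prop:local}\,(a)]
Let $n=d$, so that $m=1$. We may assume that $z$ is supported on rational points. By \cite{AK79} there is a smooth complete intersection curve $i\colon C\hookrightarrow X$ through these points. It is geometrically connected, and $z=i_*D$ for a divisor $D$ of degree $0$ on $C$. Let $J$ be the Jacobian of $C$.

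Suppose $\ell\ne p$. The group $J(K)$ has a pro-$p$ subgroup of finite index. Hence a non-zero multiple of $D$ is divisible in $\mathrm{Pic}(C)$ by every power of $\ell$. The groups $H^j(C,\mu_{\ell^s})$ are finite, so $H^2(C,\Zl(1))$ is the inverse limit of the $H^2(C,\mu_{\ell^s})$. Thus $\cl(D)=0$ in $H^2(C,\Ql(1))$, and $\cl(z)=0$.

Suppose $\ell=p$. We apply Lemma~\ref{lem:dual}. The product of $\cl(z)$ with the class of a hyperplane section vanishes, since $CH^{d+1}(X)=0$. So it is enough to consider $t\in H^2(\bX,\Qp(1))^{G_K}$ whose restriction to $\bar C$ is $0$. As the spectral sequence degenerates, $t$ has a lift $\tilde t$. By the projection formula,
$$\cl(z)\cup\tilde t=i_*\big(\cl(D)\cup i^*\tilde t\,\big).$$
Both $\cl(D)$ and $i^*\tilde t$ lie in $F^1H^2(C,\Qp(1))$. Their product is therefore, up to sign, the Tate pairing of their images
$$a,\ b\in H^1(K,M),\qquad M=H^1(\bar C,\Qp(1))=V_pJ.$$
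Here $a$ is the Kummer class of $D$.

By the weak Lefschetz theorem, $P=H^1(\bX,\Qp(1))$ embeds in $M$, as the Tate module of an abelian subvariety of $J$. If $B$ is the complementary abelian subvariety, then $M=P\oplus V_pB$, and this decomposition is orthogonal for the Weil pairing. The Gysin map $i_*\colon M\to H^{2d-1}(\bX,\Qp(d))$ is the transpose of $i^*$. It kills $V_pB$ and is an isomorphism on $P$. Since $i_*a=d_1(z)=0$, the class $a$ lies in $H^1(K,V_pB)$. Being a Kummer class, it lies in the Bloch--Kato subgroup $H^1_f(K,V_pB)$.

Let $b'$ be the image of $b$ in $H^1(K,M/P)=H^1(K,V_pB)$. Up to sign, $b'$ is the image of $t$ under the boundary map of the exact sequence
$$0\to M/P\to H^2_c(\bX\setminus\bar C,\Qp(1))\to\ker\big(H^2(\bX,\Qp(1))\to H^2(\bar C,\Qp(1))\big)\to0.$$
This is the usual comparison of an edge map with an extension class \cite[Lemma~9.5]{Jan90}. The middle term is a de Rham representation \cite{Kis02}, so $b'\in H^1_g(K,V_pB)$. For the Tate module of an abelian variety one has $H^1_g=H^1_f$, and $H^1_f(K,V_pB)$ is orthogonal to itself for the pairing given by a polarization \cite[Proposition~3.8, Example~3.11]{BK90}. Hence $a\cup b=a\cup b'=0$. This settles the case $n=d$.

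Let $n=2$, and let $Y\subset X$ be a smooth complete intersection surface. The restriction of $z$ to $Y$ lies in $F^2CH^2(Y)$, so it has class $0$ by the previous case. By the hard Lefschetz theorem, the intersection form of $\bar Y$ is non-degenerate on $H^2(\bX,\Ql)$. Thus $H^2(\bX,\Ql)\to H^2(\bar Y,\Ql)$ is a split injection of $G_K$-modules, and $d_2(z)=0$.
\end{proof}

\subsection{Good reduction}

\begin{proof}[Proof of Proposition~\ref{prop:local}\,(b)]
We may assume that $X$ has a smooth projective model $\CX$ over $\CO_K$.

If $\ell\ne p$, then $\cl(z)$ comes from $H^{2n}(\CX,\Ql(n))$. The kernel of the map from this group to $H^{2n}(\bX,\Ql(n))$ is $H^1(\kappa,H^{2n-1}(\bX,\Ql(n)))$, which is $0$ by weights. Hence $\cl(z)=0$.

If $\ell=p$, we use the syntomic cohomology of $\CX$. By \cite[\S9]{Bes00} and \cite{Niz97}, there is a map
$$\rho\colon H^{2n}_{\rm syn}(\CX,n)\to H^{2n}(X,\Qp(n))$$
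which is compatible with Chern classes. The operator $1-p^{-n}\varphi$ is bijective on the crystalline cohomology of the special fiber in degree $2n-1$, by weights. So the sequence
$$0\to H^{2n-1}_{\rm dR}(X)/\mathrm{Fil}^n\to H^{2n}_{\rm syn}(\CX,n)\to H^{2n}_{\rm dR}(X)$$
is exact. By the same references, the map from its first term to $H^1(K,H^{2n-1}(\bX,\Qp(n)))$ induced by $\rho$ is the Bloch--Kato exponential. This exponential is injective, again because $1-p^{-n}\varphi$ is bijective \cite[Corollary~3.8.4]{BK90}.

Write $z=\mathrm{ch}_n(\xi)$ with $\xi\in K_0(X)\otimes\QQ$, and extend $\xi$ to the regular scheme $\CX$. The syntomic class $u=\mathrm{ch}_n(\xi)$ satisfies $\rho(u)=\cl(z)$. Since $z$ is homologically trivial, $u$ lies in $H^{2n-1}_{\rm dR}(X)/\mathrm{Fil}^n$. Its exponential is $d_1(z)=0$. Thus $u=0$ and $\cl(z)=0$.
\end{proof}

\subsection{Abelian varieties with bad reduction}

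\begin{lem}\label{lem:lift}
Let $\ell\ne p$, and let $\CX$ be a projective strictly semistable model of $X$ over $\CO_K$. Let $Y_i$ be the components of its special fiber $Y$. Suppose that Frobenius acts semisimply on each $H^{2m}(\bar Y_i,\Ql)$. Then every $t\in W^{G_K}$ comes from $H^{2m}(\CX,\Ql(m))$.
\end{lem}

\begin{proof}
Let $X^{\nr}\subset\CX^{\nr}$ be obtained by base change to the strict henselization of $\CO_K$, and let $I\subset G_K$ be the inertia group. For a Frobenius module $N$, write $N_1$ for the generalized eigenspace of the eigenvalue $1$. The functor $N\mapsto N_1$ is exact.

The group $I$ has $\ell$-cohomological dimension $1$. Hence $H^{2m}(X^{\nr},\Ql(m))\to W^I$ is onto, and $t$ lifts to $H^{2m}(X^{\nr},\Ql(m))_1$. By proper base change, localization gives an exact sequence
$$H^{2m}(\bar Y,\Ql(m))\to H^{2m}(X^{\nr},\Ql(m))\to H^{2m+1}_{\bar Y}(\CX^{\nr},\Ql(m)).$$
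By absolute purity and duality on $\bar Y$, the last term is dual to $H^{2d+1-2m}(\bar Y,\Ql(d+1-m))$. As $Y$ is proper, this group has weights $\le-1$. So $t$ lifts to an element $t'\in H^{2m}(\bar Y,\Ql(m))_1$.

All intersections of the $Y_i$ are smooth and projective. By the Mayer--Vietoris spectral sequence, the kernel of
$$H^{2m}(\bar Y,\Ql(m))\to\bigoplus\nolimits_iH^{2m}(\bar Y_i,\Ql(m))$$
has negative weights. The hypothesis therefore implies that Frobenius acts trivially on $H^{2m}(\bar Y,\Ql(m))_1$. Thus $t'$ is invariant. Since $\kappa$ has cohomological dimension $1$, it lifts to $H^{2m}(Y,\Ql(m))=H^{2m}(\CX,\Ql(m))$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}\,(c)]
By K\"unnemann's theorem (\cite{Kun98}, see also \cite{Kun01}), after a finite extension of $K$ the abelian variety $X$ has a projective strictly semistable model $\CX$ in which each $Y_i$ is a bundle of smooth projective toric varieties over an abelian variety. The cohomology of $\bar Y_i$ is generated by divisor classes and by the cohomology of that abelian variety. So Frobenius acts semisimply on it, and Lemma~\ref{lem:lift} applies.

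Let $t\in W^{G_K}$, and choose a lift $\tilde t$ which extends to $\CX$. The class $\cl(z)$ extends to $\CX$ as well. Hence $\cl(z)\cup\tilde t$ comes from
$$H^{2d+2}(\CX,\Ql(d+1))=H^{2d+2}(Y,\Ql(d+1)).$$
This group is $0$, because $Y$ has dimension $d$ over a finite field. We conclude by Lemma~\ref{lem:dual}.
\end{proof}

\section{Construction of Tate places}\label{sec:tate}

Let $k$ be a number field and $L$ a finite extension of $\Ql$. A \emph{representation} of $G_k$ means a continuous representation on a finite-dimensional $L$-vector space, unramified outside a finite set of places. Its \emph{monodromy group} is the Zariski closure of the image.

\begin{defn}
For a representation $R$ of $G_k$, put
$$\Sha^1(k,R)=\ker\Big(H^1(k,R)\to\prod\nolimits_{v}H^1(k_v,R)\Big),$$
where $v$ runs over all places of $k$. A \emph{Tate place} of $R$ is a finite place at which $R$ is unramified and Frobenius has the eigenvalue $1$.
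\end{defn}

A cocycle representing a class of $\Sha^1(k,R)$ vanishes on every inertia group that acts trivially on $R$. It therefore factors through $G_S$ for a finite set $S$ depending only on $R$. The functor $\Sha^1(k,-)$ commutes with direct sums and with extension of $L$. For a finite extension $k'/k$, restriction $\Sha^1(k,R)\to\Sha^1(k',R)$ is injective. If $R'$ is a representation of $G_{k'}$, then Shapiro's lemma for $k$ and for its completions gives
\begin{equation}\label{shapiro}
\Sha^1(k,\mathrm{Ind}_{G_{k'}}^{G_k}R')=\Sha^1(k',R').
\end{equation}

An unramified class is automatically trivial at an unramified place which is not a Tate place. The next proposition shows that a positive density of Tate places suffices to detect all classes.

\begin{prop}\label{prop:cheb}
Let $R$ be an irreducible representation of $G_k$. Suppose that there is a non-empty open subset $\Omega\subset G_k$ all of whose elements have the eigenvalue $1$ on $R$. Then $\Sha^1(k,R)=0$.
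\end{prop}

\begin{proof}
Suppose that the cocycle $\beta\colon G_k\to R$ represents a non-zero class of $\Sha^1(k,R)$. Both $R$ and $\beta$ factor through some $G_S$. Let $N$ be the kernel of $G_k\to\GL(R)$. By Proposition~\ref{prop:lie} we have $H^1(G_k/N,R)=0$, so $\beta$ is not identically zero on $N$. On $N$ it is a homomorphism satisfying $\beta(g\nu g^{-1})=g\beta(\nu)$. As $R$ is irreducible, $\beta(N)$ spans $R$ over $L$.

We may replace $\Omega$ by $N\Omega$. Let $r$ be the largest rank of $g-1$ for $g\in\Omega$, and let it be attained at $g_0$. By hypothesis $r<\dim R$. For $\nu\in N$ we have $\beta(\nu g_0)=\beta(\nu)+\beta(g_0)$, and $\nu g_0$ acts on $R$ as $g_0$ does. After replacing $g_0$ by a suitable $\nu g_0$, we may thus assume that $\beta(g_0)\notin(g_0-1)R$. The set
$$\Omega'=\big\{g\in\Omega\ :\ \dim\big((g-1)R+L\beta(g)\big)\ge r+1\big\}$$
is open and contains $g_0$. For $g\in\Omega'$ the rank of $g-1$ is at most $r$, so $\beta(g)\notin(g-1)R$. By Chebotarev's theorem, the image of $\Omega'$ in $G_S$ contains a Frobenius element at some place $v\notin S$. Then $\beta$ is not a coboundary on the corresponding decomposition group. This is a contradiction.
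\end{proof}

\begin{lem}\label{lem:orth}
Let $R$ be an irreducible representation of $G_k$ preserving a non-degenerate quadratic form. If $\dim R$ is odd, or if some element of $G_k$ has determinant $-1$ on $R$, then $\Sha^1(k,R)=0$.
\end{lem}

\begin{proof}
For an orthogonal transformation $g$ one has
$$\det(1-g)=\det(-g)\det(1-g^{-1})=\det(-g)\det(1-g).$$
So $g$ has the eigenvalue $1$ whenever $\det(-g)=-1$. This condition defines an open subset of $G_k$. It contains the identity if $\dim R$ is odd, and it contains the elements of determinant $-1$ if $\dim R$ is even. Now apply Proposition~\ref{prop:cheb}.
\end{proof}

We fix $k\subset\bar\QQ$. If $c\in G_\QQ$ is a complex conjugation, we write $R^c$ for the representation $h\mapsto R(chc)$. It is defined on an open subgroup of $G_k$.

\begin{thm}\label{thm:criterion}
Let $R$ be a representation of $G_k$ which is absolutely irreducible on every open subgroup. Suppose that one of the following conditions holds.
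\begin{itemize}
\item[\rm (Z)] A maximal torus of the identity component of the monodromy group fixes a non-zero vector of $R\otimes_L\bar L$.
\item[\rm (C)] The dimension of $R$ is odd, and for some complex conjugation $c$ the representations $R^c$ and $R^\vee$ are isomorphic on an open subgroup.
\end{itemize}
Then $\Sha^1(k,R)=0$.
\end{thm}

\begin{proof}
Assume (Z). The semisimple part of any element of the identity component lies in a maximal torus, and all maximal tori are conjugate. So every such element has the eigenvalue $1$. The inverse image of the identity component is open in $G_k$, and Proposition~\ref{prop:cheb} applies.

Assume (C). We may enlarge $k$ so that it is totally imaginary and Galois over $\QQ$, and so that $R^c\simeq R^\vee$ on all of $G_k$. If $R^c\simeq R$, then $R$ is self-dual and absolutely irreducible of odd dimension. It is thus orthogonal, and we conclude by Lemma~\ref{lem:orth}.

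So suppose that $R^c\not\simeq R$. Let $k^+\subset k$ be the fixed field of $c$. Then $G_{k^+}=G_k\sqcup G_kc$, and $\mathrm{Ind}_{G_k}^{G_{k^+}}R$ is irreducible by Mackey's criterion. Choose a basis of $R$ and an invertible matrix $J$ with
$$R(chc)=J\,\tp R(h)^{-1}J^{-1},\qquad h\in G_k.$$
Applying this identity twice shows that $J\,\tp J^{-1}$ commutes with $R$. By Schur's lemma $\tp J=\pm J$. A skew-symmetric matrix of odd size is singular, so $\tp J=J$.

Let $g=hc$ be any element of the coset $G_kc$, and put $A=R(h)J$. Then $g^2=h\cdot chc$, and
$$R(g^2)=R(h)\,J\,\tp R(h)^{-1}J^{-1}=A\,\tp A^{-1},\qquad R(g^2)-1=(A-\tp A)\,\tp A^{-1}.$$
The matrix $A-\tp A$ is skew-symmetric of odd size. Hence $g^2$ fixes a non-zero vector $x\in R$. In $\mathrm{Ind}\,R=R\oplus gR$, the element $g$ then fixes the non-zero vector $x+gx$. Thus Proposition~\ref{prop:cheb} applies to $\mathrm{Ind}\,R$ over $k^+$, with $\Omega=G_kc$. By \eqref{shapiro} we obtain $\Sha^1(k,R)=0$.
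\end{proof}

\begin{lem}\label{lem:hecke}
The $\ell$-adic character $\chi$ attached to an algebraic Hecke character of weight $0$ satisfies {\rm (C)}, for every complex conjugation $c$.
\end{lem}

\begin{proof}
We may assume that $k$ is Galois over $\QQ$. Let $\sum_\sigma a_\sigma\sigma$ be the infinity type, where $\sigma$ runs over $\mathrm{Gal}(k/\QQ)$. Purity of weight $0$ means that $a_\sigma+a_{\iota\sigma}=0$ for every $\sigma$ and every complex conjugation $\iota$ (see \cite[Chapter~II]{Ser68}). Taking $\iota=\sigma c\sigma^{-1}$ gives $a_\sigma+a_{\sigma c}=0$. So $\chi\chi^c$ has trivial infinity type, and is therefore of finite order.
\end{proof}

\section{Vanishing of cycle classes}\label{sec:global}

We return to a variety $X$ over a number field $k$, with the notation \eqref{VW}.

\subsection{Reduction to everywhere locally trivial classes}

\begin{hyp}\label{hyp}
For every finite place $v$ of $k$, the map $d_2$ vanishes on $F^2CH^n(X_{k_v})$.
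\end{hyp}

By Proposition~\ref{prop:local}, this holds for every $X$ and $\ell$ when $n=2$ or $n=d$. It holds for every $n$ when $X$ is an abelian variety with potentially good reduction above $\ell$.

\begin{thm}\label{thm:bound}
Assume Hypothesis~\ref{hyp}. There is an admissible set $S$ such that the classes $y(z)$, for $z\in F^2CH^n(X)$, span a subspace of $H^{2n}(\CX,\Ql(n))$ of dimension at most $\dim\Sha^1(k,W)$. In particular, if $\Sha^1(k,W)=0$, then Conjecture~\ref{conj} holds for $X$, $n$ and $\ell$, and the image of $F^2CH^n(X)$ in $H^{2n}(X,\Zl(n))$ is finite.
\end{thm}

\begin{proof}
For admissible $S$, let $\Sha^i_S(-)$ be the kernel of $H^i(G_S,-)\to\prod_{v\in S}H^i(k_v,-)$. We regard the finite-dimensional spaces $\Sha^1_S(W)$ as subspaces of $H^1(k,W)$. If $S\subset S'$, a class that is trivial at the places of $S'\setminus S$ is unramified there. Hence $\Sha^1_{S'}(W)\subset\Sha^1_S(W)$. The intersection of all these spaces is $\Sha^1(k,W)$. So we can choose $S$ with
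$$\Sha^1_S(W)=\Sha^1(k,W).$$

By Lemma~\ref{lem:model} and Hypothesis~\ref{hyp}, each $y(z)$ lies in $\Sha^2_S(V)$; the archimedean places impose no condition on $\Ql$-vector spaces. By Proposition~\ref{prop:pt}\,(b), the space $\Sha^2_S(V)$ is dual to $\Sha^1_S(W)$. This proves the bound.

If $\Sha^1(k,W)=0$, then the integral classes of the closures lie in the torsion subgroup of $H^{2n}(\CX,\Zl(n))$. That subgroup is finite by \eqref{leray}. It remains to restrict to $X$.
\end{proof}

\subsection{Abelian varieties and surfaces}

In all the cases of Theorem~\ref{thm:main}, Hypothesis~\ref{hyp} is satisfied. For (i) this uses that CM abelian varieties have potentially good reduction everywhere \cite{ST68}. So Theorem~\ref{thm:main} follows from Theorem~\ref{thm:bound} and the next result.

\begin{thm}\label{thm:cases}
In each of the cases {\rm (i)--(v)} of Theorem~\ref{thm:main}, one has $\Sha^1(k,W)=0$.
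\end{thm}

\begin{proof}
In cases (i)--(iv) we shall see that $W$ is semisimple. After enlarging $k$ and $L$, the monodromy group is then connected and reductive, and $W\otimes L$ is a direct sum of absolutely irreducible representations $R$. An open subgroup is Zariski dense in the monodromy group, so each $R$ stays absolutely irreducible on it. By Theorem~\ref{thm:criterion}, it suffices to check that every $R$ satisfies (Z) or (C).

\smallskip
(i) By the theory of complex multiplication \cite{ST68}, after enlarging $k$ and $L$, the module $H^1(\bX,L)$ is a direct sum of characters attached to algebraic Hecke characters. Thus $W\otimes L=\big(\bigwedge^{2m}H^1(\bX,L)\big)(m)$ is a direct sum of such characters, of weight $0$. They satisfy (C) by Lemma~\ref{lem:hecke}.

\smallskip
(ii) Let $\mathbf G$ be the identity component of the monodromy group of $V_\ell X$, taken over $\Qlb$. By Faltings \cite{Fal83}, $\mathbf G$ is reductive and its commutant is $\End(\bX)\otimes\Qlb$. An element of the center of $\mathbf G$ belongs to this commutant, and it commutes with the commutant. By the hypothesis on $\End(\bX)$, it is a scalar $\lambda$.

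The Weil pairing shows that $\mathbf G$ acts on $\Ql(1)$ through its similitude character, so $\lambda$ acts there by $\lambda^2$. It acts on $H^{2m}(\bX,\Ql)$ by $\lambda^{-2m}$. Hence the center of $\mathbf G$ acts trivially on $W$. The highest weight of each constituent $R$ is then in the root lattice. An irreducible representation with this property has $0$ as a weight \cite[\S13.4, \S21.3]{Hum72}. Thus $R$ satisfies (Z).

\smallskip
(iii) Write $H^2(X(\mathbb{C}),\QQ(1))=NS(\bX)_\QQ\oplus T$, where $T$ is the transcendental part. An open subgroup of $G_k$ acts trivially on the first summand, whose constituents therefore satisfy (Z). The Mumford--Tate conjecture holds for K3 surfaces \cite{Tan95,And96}. So $W$ is semisimple, and the identity component of the monodromy group of $T\otimes\Ql$ is the Hodge group of $T$, extended to $\Ql$.

By Zarhin \cite{Zar83}, the endomorphism algebra $E$ of the Hodge structure $T$ is a totally real field or a CM field. In the first case the Hodge group is the Weil restriction of a special orthogonal group of the $E$-vector space $T$. If the Picard number is odd, then so is $\dim_\QQ T$. Hence $E$ is totally real and $\dim_ET$ is odd. Each constituent of $T\otimes\Qlb$ is then the standard representation of a special orthogonal group in an odd number of variables, and satisfies (Z).

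If the Picard number is $20$, then $\dim T=2$ and the Hodge group is a torus. The constituents are Hodge--Tate characters of weight $0$. They come from algebraic Hecke characters \cite[Chapter~III]{Ser68}, and Lemma~\ref{lem:hecke} applies.

\smallskip
(iv) Let $E$ be a CM field, and let $D$ be a central division algebra of degree $3$ over $E$ with an involution of the second kind. The associated unitary group is assumed to have signature $(2,1)$ at one real place and to be compact at the others. The Shimura surfaces $\mathcal S$ of the similitude group are projective and are defined over $E$. After enlarging $k$, the module $H^2(\bX,\Qlb)$ is a direct summand of $H^2(\bar{\mathcal S},\Qlb)$.

We use the following description of the latter, which comes from Rogawski's classification and multiplicity one theorem \cite[\S14.6, \S15.3]{Rog90}, from \cite{Kot92}, and from \cite[\S1, Theorem~2.2.1]{BR92}. The $G_E$-module $H^2(\bar{\mathcal S},\Qlb)$ is a direct sum of algebraic Hecke characters and of irreducible three-dimensional representations $r\otimes\psi$. Here $\psi$ is an algebraic Hecke character, and $r$ is attached to a conjugate self-dual cuspidal representation of $\GL_3$ over $E$, so that $r$ has weight $2$ and $r^c\simeq r^\vee(-2)$. Moreover, $r$ is either irreducible on every open subgroup, or induced from an algebraic Hecke character of a cubic extension.

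In particular $W$ is semisimple. Its one-dimensional constituents, including those that come from an induced $r$, satisfy (C) by Lemma~\ref{lem:hecke}. Any other constituent is of the form $R=(r\otimes\psi)(1)$, with $\psi$ of weight $0$. Then
$$R^c\simeq R^\vee\otimes\psi\psi^c,$$
and $\psi\psi^c$ is of finite order by Lemma~\ref{lem:hecke}. As $\dim R=3$, condition (C) holds.

\smallskip
(v) Let $B$ be the variety of smooth surfaces of degree $e$ in $\mathbb{P}^3_k$. We have $W=\Ql\oplus R$, where $R$ is the primitive part, and $R$ is the fiber of an orthogonal local system on $B$. By Lefschetz theory, the geometric monodromy group acts absolutely irreducibly on $R$ and contains reflections \cite[\S4.4]{Del80}. By \cite[\S10.6]{Ser97}, for all points of $B(k)$ outside a thin set, $G_k$ and $\pi_1(B)$ have the same image in $\GL(R)$. For such a point, $R$ is an irreducible $G_k$-module on which some element has determinant $-1$. Lemma~\ref{lem:orth} applies to $R$ and to $\Ql$.
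\end{proof}

\begin{rmks}\label{rmks}
(i) Correspondences act on continuous cohomology and respect its filtration. So Conjecture~\ref{conj} passes to direct summands of Chow motives. By Theorem~\ref{thm:main}\,(i), it holds for all $n$ and $\ell$ on every variety whose Chow motive over $\bar k$ is a summand of a sum of Tate twists of motives of CM abelian varieties. Products of curves with CM Jacobians are examples, and so are Fermat hypersurfaces \cite{SK79}.

(ii) The space $\Sha^1(k,W)$ is contained in the Selmer group $H^1_f(k,W)$, which the Bloch--Kato conjectures predict to be $0$ since $W$ is pure of weight $0$. By Theorem~\ref{thm:bound}, that prediction implies Conjecture~\ref{conj} for zero-cycles and for cycles of codimension $2$ on every $X$.

(iii) Let $X=E_1\times E_2$, where the $E_i$ are geometrically non-isogenous elliptic curves without complex multiplication. The constituent $V_\ell E_1\otimes V_\ell E_2(-1)$ of $W$ has monodromy group $\SO_4$, and a general element of this group does not have the eigenvalue $1$. The Tate places are those at which the two reductions are isogenous, and they have density $0$. Infinitely many places of geometrically isogenous reduction exist \cite{Cha18}, but we cannot show that they detect all classes. In this case we only have the result of the next section.
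\end{rmks}

\section{Comparison with finite coefficients}\label{sec:finite}

Modulo $\ell^s$ there are always many places at which Frobenius has the eigenvalue $1$. This allows us to drop conditions (Z) and (C), at the cost of a weaker conclusion.

\begin{thm}\label{thm:finite}
Assume Hypothesis~\ref{hyp}, and suppose that $W$ is semisimple. Then the image of $F^2CH^n(X)$ in $\varprojlim_sH^{2n}(X,\ZZ/\ell^s(n))$ is finite.
\end{thm}

For abelian varieties and products of curves, $W$ is semisimple by \cite{Fal83}. For K3 surfaces it is semisimple by \cite{Tan95,And96}. So Theorem~\ref{thm:weak} is a special case.

\begin{proof}
Fix an admissible set $S$. The image in question lies in a quotient of the finitely generated $\Zl$-module $H^{2n}(\CX,\Zl(n))$. So it suffices to show that the image of each $z\in F^2CH^n(X)$ is torsion, and we may replace $z$ by non-zero multiples. By restriction and corestriction we may assume that $k$ is totally imaginary. Then $G_k$ and $G_S$ have $\ell$-cohomological dimension at most $2$.

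Put $T=H^{2n-2}(\bX,\Zl(n))$. Write $V=\bigoplus_iV_i$ with $V_i$ irreducible. Choose stable lattices $T_i\subset V_i$ and an equivariant map $\bigoplus_iT_i\to T$ with finite cokernel. By \eqref{leray} and Lemma~\ref{lem:model}, after multiplying $z$, the class of its closure in $H^{2n}(\CX,\Zl(n))$ is the image of an element $(y_i)\in\bigoplus_iH^2(G_S,T_i)$.

By Hypothesis~\ref{hyp}, the images of the $y_i$ in $H^2(k_v,T_i)$ are torsion for $v\in S$. After a further multiplication they are $0$. For $v\notin S$ they are $0$ as well, since the restriction map factors through $H^2$ of the Galois group of the residue field. So for every $s$, the image $y_{i,s}\in H^2(k,T_i/\ell^s)$ of $y_i$ is everywhere locally trivial. By the functoriality of the spectral sequences, the class of $z$ in $H^{2n}(X,\ZZ/\ell^s(n))$ is the image of $(y_{i,s})_i$. It remains to bound the exponent of $\Sha^2(k,T_i/\ell^s)$ independently of $s$.

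Let $\Lambda=\Hom(T_i,\Zl(1))$, and let $G$ be the image of $G_k$ in $\GL(\Lambda)$. By Proposition~\ref{prop:pt}\,(a), the group $\Sha^2(k,T_i/\ell^s)$ is dual to $\Sha^1(k,\Lambda/\ell^s)$. Over the splitting field of $\Lambda/\ell^s$, a class in the latter group becomes a homomorphism which is trivial on all decomposition groups. It is then $0$ by Chebotarev's theorem. Hence $\Sha^1(k,\Lambda/\ell^s)$ is a subgroup of $H^1(G,\Lambda/\ell^s)$. In the exact sequence
$$H^1(G,\Lambda)\to H^1(G,\Lambda/\ell^s)\to H^2(G,\Lambda)$$
the outer terms do not depend on $s$, and they are finite by Proposition~\ref{prop:lie}. This gives the required bound.
\end{proof}

The kernel of $H^{2n}(X,\Zl(n))\to\varprojlim_sH^{2n}(X,\ZZ/\ell^s(n))$ consists of the classes divisible by every power of $\ell$. We do not know that such classes are torsion, so Theorem~\ref{thm:finite} does not by itself give Conjecture~\ref{conj}.

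\appendix
\section{Galois cohomology}

We record the two general results used above. For a finite $G_k$-module $M$, the group $\Sha^i(k,M)$ is the kernel of $H^i(k,M)\to\prod_vH^i(k_v,M)$, the product being over all places.

\begin{prop}[Poitou--Tate]\label{prop:pt}
Let $k$ be a number field.
\begin{itemize}
\item[\rm (a)] For a finite $G_k$-module $M$, the groups $\Sha^2(k,M)$ and $\Sha^1(k,\Hom(M,\bar k^\times))$ are finite and dual to each other.
\item[\rm (b)] Let $S$ be a finite set of places containing those above $\ell$ and $\infty$, and let $V$ be a $\Ql$-representation of $G_S$. Then $\Sha^2_S(V)$ and $\Sha^1_S(V^\vee(1))$ are finite-dimensional and dual to each other.
\end{itemize}
\end{prop}

\begin{proof}
Assertion (a), and its analogue for finite $G_S$-modules of $\ell$-power order, are \cite[I, Theorem~4.10]{Mil06}. For (b), choose a stable lattice $T\subset V$ and put $\Lambda=\Hom(T,\Zl(1))$. For finite $S$, the cohomology groups of $G_S$ and of the $G_{k_v}$ with coefficients in $T/\ell^s$ or $\Lambda/\ell^s$ are finite. Passing to the limit, we see that $\Sha^2_S(T)$ is the Pontryagin dual of $\Sha^1_S(\Lambda\otimes\Ql/\Zl)$. The map
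$$\Sha^1_S(\Lambda)\otimes\Ql/\Zl\to\Sha^1_S(\Lambda\otimes\Ql/\Zl)$$
has finite kernel and cokernel. This gives (b).
\end{proof}

\begin{prop}[cf.\ \cite{Ser71}]\label{prop:lie}
Let $R$ be a finite-dimensional vector space over a finite extension $L$ of $\Ql$, and let $G\subset\GL(R)$ be a compact subgroup which acts irreducibly. Then $H^i(G,R)=0$ for $i\ge1$. If $\Lambda\subset R$ is a stable lattice, then $H^i(G,\Lambda)$ is finite for $i\ge1$.
\end{prop}

\begin{proof}
The group $G$ is an $\ell$-adic Lie group. Let $\mathfrak g$ be its Lie algebra over $\Ql$. The subspace $R^{\mathfrak g}$ is an $L$-subspace stable under $G$, so it is $R$ or $0$. In the first case $G$ is finite and the assertions are clear.

Assume $R^{\mathfrak g}=0$. As a $\Ql[G]$-module, $R$ is the sum of the $L$-multiples of any simple submodule, and is therefore semisimple. By Clifford's theorem it is semisimple over every open normal subgroup, and hence over $\mathfrak g$. As $\mathfrak g$ acts faithfully, it is reductive. The cohomology of a reductive Lie algebra with coefficients in a semisimple module without invariants is $0$ in all degrees \cite[Theorem~10]{HS53}. By Lazard's theorem \cite[V.2.4.10]{Laz65}, we get $H^i(G,R)=H^i(\mathfrak g,R)^G=0$. Finally, the cohomology of a compact $\ell$-adic Lie group with coefficients in a lattice is finitely generated over $\Zl$ \cite[Chapter~V]{Laz65}. So $H^i(G,\Lambda)$ is finite.
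\end{proof}

\begin{thebibliography}{Mum68}
\addcontentsline{toc}{section}{References}

\bibitem[AK79]{AK79} A. Altman and S. Kleiman, \emph{Bertini theorems for hypersurface sections containing a subscheme}, Comm. Algebra {\bf 7} (1979), 775--790.

\bibitem[And96]{And96} Y. Andr\'e, \emph{On the Shafarevich and Tate conjectures for hyperk\"ahler varieties}, Math. Ann. {\bf 305} (1996), 205--248.

\bibitem[Bei85]{Bei85} A. Beilinson, \emph{Higher regulators and values of $L$-functions}, J. Soviet Math. {\bf 30} (1985), 2036--2070.

\bibitem[Bes00]{Bes00} A. Besser, \emph{Syntomic regulators and $p$-adic integration I: rigid syntomic regulators}, Israel J. Math. {\bf 120} (2000), 291--334.

\bibitem[BK90]{BK90} S. Bloch and K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}. In: The Grothendieck Festschrift I, pp. 333--400, Birkh\"auser, 1990.

\bibitem[BR92]{BR92} D. Blasius and J. Rogawski, \emph{Tate classes and arithmetic quotients of the two-ball}. In: The zeta functions of Picard modular surfaces, pp. 421--444, Univ. Montr\'eal, 1992.

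\bibitem[Cha18]{Cha18} F. Charles, \emph{Exceptional isogenies between reductions of pairs of elliptic curves}, Duke Math. J. {\bf 167} (2018), 2039--2072.

\bibitem[Del68]{Del68} P. Deligne, \emph{Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES {\bf 35} (1968), 107--126.

\bibitem[Del80]{Del80} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES {\bf 52} (1980), 137--252.

\bibitem[EH17]{EH17} H. Esnault and M. Harris, \emph{Chern classes of automorphic vector bundles}, Pure Appl. Math. Q. {\bf 13} (2017), 193--213.

\bibitem[EH19]{EH19} H. Esnault and M. Harris, \emph{Chern classes of automorphic vector bundles, II}, \'Epijournal G\'eom. Alg\'ebrique {\bf 3} (2019), Art. 14.

\bibitem[Fal83]{Fal83} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. {\bf 73} (1983), 349--366.

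\bibitem[Fla92]{Fla92} M. Flach, \emph{A finiteness theorem for the symmetric square of an elliptic curve}, Invent. Math. {\bf 109} (1992), 307--327.

\bibitem[Fuj02]{Fuj02} K. Fujiwara, \emph{A proof of the absolute purity conjecture (after Gabber)}. In: Algebraic geometry 2000, Azumino, pp. 153--183, Math. Soc. Japan, 2002.

\bibitem[GL23]{GL23} E. Gazaki and J. Love, \emph{Hyperelliptic curves mapping to abelian varieties and applications to Beilinson's conjecture for zero-cycles}, arXiv:2309.06361.

\bibitem[HS53]{HS53} G. Hochschild and J.-P. Serre, \emph{Cohomology of Lie algebras}, Ann. of Math. (2) {\bf 57} (1953), 591--603.

\bibitem[Hum72]{Hum72} J. Humphreys, \emph{Introduction to Lie algebras and representation theory}, Springer, 1972.

\bibitem[Jan88]{Jan88} U. Jannsen, \emph{Continuous \'etale cohomology}, Math. Ann. {\bf 280} (1988), 207--245.

\bibitem[Jan89]{Jan89} U. Jannsen, \emph{On the $\ell$-adic cohomology of varieties over number fields and its Galois cohomology}. In: Galois groups over $\QQ$, pp. 315--360, Springer, 1989.

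\bibitem[Jan90]{Jan90} U. Jannsen, \emph{Mixed motives and algebraic $K$-theory}, Lecture Notes in Math., vol. 1400, Springer, 1990.

\bibitem[Kis02]{Kis02} M. Kisin, \emph{Potential semi-stability of $p$-adic \'etale cohomology}, Israel J. Math. {\bf 129} (2002), 157--173.

\bibitem[Kot92]{Kot92} R. Kottwitz, \emph{On the $\lambda$-adic representations associated to some simple Shimura varieties}, Invent. Math. {\bf 108} (1992), 653--665.

\bibitem[K\"un98]{Kun98} K. K\"unnemann, \emph{Projective regular models for abelian varieties, semistable reduction, and the height pairing}, Duke Math. J. {\bf 95} (1998), 161--212.

\bibitem[K\"un01]{Kun01} K. K\"unnemann, \emph{Height pairings for algebraic cycles on abelian varieties}, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 34} (2001), 503--523.

\bibitem[Laz65]{Laz65} M. Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES {\bf 26} (1965), 5--219.

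\bibitem[Mil06]{Mil06} J. S. Milne, \emph{Arithmetic duality theorems}, second edition, BookSurge, 2006.

\bibitem[Mum68]{Mum68} D. Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. {\bf 9} (1968), 195--204.

\bibitem[Niz97]{Niz97} W. Nizio{\l}, \emph{On the image of $p$-adic regulators}, Invent. Math. {\bf 127} (1997), 375--400.

\bibitem[NT23]{NT23} J. Newton and J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. {\bf 25} (2023), 1919--1967.

\bibitem[Ras95]{Ras95} W. Raskind, \emph{Higher $l$-adic Abel--Jacobi mappings and filtrations on Chow groups}, Duke Math. J. {\bf 78} (1995), 33--57.

\bibitem[Rog90]{Rog90} J. Rogawski, \emph{Automorphic representations of unitary groups in three variables}, Ann. of Math. Studies, vol. 123, Princeton Univ. Press, 1990.

\bibitem[Ser68]{Ser68} J.-P. Serre, \emph{Abelian $l$-adic representations and elliptic curves}, Benjamin, 1968.

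\bibitem[Ser71]{Ser71} J.-P. Serre, \emph{Sur les groupes de congruence des vari\'et\'es ab\'eliennes. II}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 35} (1971), 731--737.

\bibitem[Ser97]{Ser97} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, third edition, Vieweg, 1997.

\bibitem[SK79]{SK79} T. Shioda and T. Katsura, \emph{On Fermat varieties}, T\^ohoku Math. J. {\bf 31} (1979), 97--115.

\bibitem[ST68]{ST68} J.-P. Serre and J. Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. (2) {\bf 88} (1968), 492--517.

\bibitem[Tan95]{Tan95} S. Tankeev, \emph{Surfaces of type K3 over number fields and the Mumford--Tate conjecture. II}, Izv. Math. {\bf 59} (1995), 619--646.

\bibitem[TW95]{TW95} R. Taylor and A. Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. (2) {\bf 141} (1995), 553--572.

\bibitem[XZ17]{XZ17} L. Xiao and X. Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.

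\bibitem[Zar83]{Zar83} Yu. Zarhin, \emph{Hodge groups of K3 surfaces}, J. Reine Angew. Math. {\bf 341} (1983), 193--220.

\end{thebibliography}
\end{document}
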